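# Isolated Singularities of the CR Yamabe Equation on Strictly Pseudoconvex Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Caffarelli–Gidas–Spruck theorem for non-spherical CR structures. In real dimension at most 15, a positive solution of the CR Yamabe equation with an isolated singularity either extends smoothly or is asymptotic to a Fowler solution of the Heisenberg group. The same holds in every dimension if the Chern tensor or its first horizontal derivative is nonzero at the singular point. In all sufficiently large dimensions the unrestricted statement is false, even for smooth hypersurfaces.

## 1. Introduction

Singular solutions of the Yamabe equation describe the ends of conformal metrics of constant positive scalar curvature. Caffarelli–Gidas–Spruck [CGS] proved that, on a flat background, an isolated singularity is either removable or modelled on a Fowler solution; see also [KMPS]. For a general metric this was shown by Marques [M] in dimensions at most five and by Xiong–Zhang [XZ] in dimension six. Han–Jiang–Wang–Xiong–Zhang [H1, H2] recently proved it through dimension 29 and disproved it from dimension 30 on.

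We study the corresponding problem in CR geometry. Let $(M^{2n+1},\theta)$ be a smooth strictly pseudoconvex pseudohermitian manifold with Webster curvature $R_\theta$, in the conventions of [Le]. The form $u^{2/n}\theta$ has constant positive Webster curvature when
$$
L_\theta u:=-\Delta_\theta u+\frac{n}{2n+2}R_\theta u=u^q,\qquad u>0,\qquad q=1+\frac2n. \tag{1.1}
$$
We consider smooth solutions of (1.1) in a punctured neighborhood of a point $p$.

The flat model is the Heisenberg group $\mathbb H^n=\mathbb C^n\times\mathbb R$, with
$$
\theta_0=dt+\tfrac i2\sum(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha),\quad Z_\alpha=\partial_{z_\alpha}+\tfrac i2\bar z_\alpha\partial_t,\quad w=t+\tfrac i2|z|^2,\quad \rho=|w|^{1/2}.
$$
There (1.1) reads $-\Delta u=u^q$, where $\Delta=\sum(Z_\alpha\bar Z_\alpha+\bar Z_\alpha Z_\alpha)$. Its entire solutions are the Jerison–Lee bubbles [JL, CLMR, Li, LLM]. Xu–Yang [XY] and Liao–Zhou [LZ] proved the bound $u\asymp\rho^{-n}$ at a nonremovable singularity. Liao–Zhou also classified the singular solutions on $\mathbb H^n\setminus\{0\}$, called *Fowler solutions*, and proved convergence to one of them. These results concern the flat structure. We are not aware of any result for a structure that is not spherical near $p$.

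An *adapted chart* at $p$ is a contactomorphism from a neighborhood of $0\in\mathbb H^n$ to a neighborhood of $p$ that sends $0$ to $p$ and is complex linear on the contact plane at $0$. In such a chart, $u$ denotes the conformal factor of the same contact form with respect to $\theta_0$. We call $p$ a singularity of *Fowler type* if
$$
u=F\,(1+O(\rho^\beta))\qquad\text{as }\rho\to0
$$
for some Fowler solution $F$ and some $\beta>0$. Two adapted charts differ by a rotation and a dilation up to a relative error $O(\rho)$, so this notion does not depend on the chart.

Let $S$ denote the Chern tensor, and $\nabla_\theta$ the horizontal covariant derivative.

**Theorem 1.1.** *Let $u$ solve (1.1) in a punctured neighborhood of $p$. Assume that either*

1. *$n\le7$, or*
2. *$|S(p)|+|\nabla_\theta S(p)|>0$.*

*Then $u$ extends to a smooth positive solution across $p$, or $p$ is a singularity of Fowler type.*

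In general, the only obstruction is the growth of $u$. Let $d$ be the Carnot–Carathéodory distance.

**Theorem 1.2.** *For every $n\ge1$ and every CR structure, the conclusion of Theorem 1.1 holds if $u\le C\,d(\cdot,p)^{-n}$ near $p$.*

This growth bound can fail.

**Theorem 1.3.** *For every sufficiently large $n$ there are a smooth strictly pseudoconvex hypersurface $M\subset\mathbb C^{n+1}$, a point $p\in M$, and a solution $u$ of (1.1) in a punctured neighborhood of $p$ such that*
$$
\limsup_{x\to p}d(x,p)^nu(x)=\infty .
$$
*Moreover, $M$ agrees with the Heisenberg quadric to infinite order at $p$.*

**Remark 1.4.**

1. Theorems 1.1 and 1.2 use neither embeddability nor a mass condition.
2. We do not determine the exact dimension at which the unrestricted statement begins to fail.

Our proofs rescale at peaks and use the entire classification, with no energy bound. At necks they use the sign of the Pohozaev integral. This is the method of Schoen and Y. Y. Li, carried out on $\mathbb H^n$ in [PR, QTW].

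The CR structure enters through a quadratic form, as in the Riemannian compactness theory [KMS]. For compactness of the CR Yamabe problem, such a form was studied in Jerison–Lee coordinates by Ahmedou–Tang–Wang–Zhang [ATWZ]. The underlying second variation is treated in [ACMY]. We obtain a diagonal formula for the form from contact invariance.

To prove the upper bound, we truncate the rescaled solution at twice the bubble. Everything outside the peak, including the singularity, then becomes one nonnegative measure. This measure and the CR structure both push the bubble towards larger scales, which is impossible. Testing against a Jacobi field at this stage, and iterating the Pohozaev identity across necks, have Riemannian precedents in [H1]. Theorem 1.3 follows the plan of [B, H2]. The polynomials and the symmetry reduction used for it come from the noncompactness examples in [ATWZ].

Section 2 develops the quadratic form. Section 3 proves the upper bound, and Section 4 analyzes solutions that satisfy it. Section 5 contains the gluing construction. The main theorems are deduced in Section 6.

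**Notation.**

- $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$ has generator $\Xi$, and $T=\partial_t$. We write $u_\lambda=\lambda^nu\circ\delta_\lambda$ and $\dot u=\Xi u+nu$. A *similarity* is a left translation composed with a dilation.
- Degrees of polynomials give $t$ weight two. $\nabla$ is the horizontal gradient, and $Z^2f=(Z_\alpha Z_\beta f)$.
- $E$ is the completion of $C_c^\infty(\mathbb H^n)$ in the norm $\|v\|=\|\nabla v\|_{L^2}$. The pairing $\langle\cdot,\cdot\rangle$ uses Lebesgue measure.
- $\chi_r=\chi(\rho/r)$, where $\chi$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.
- We use the standard subelliptic Harnack inequality, maximum principle and interior estimates, and pass to subsequences without comment.

## 2. Preliminaries

### 2.1. The conformal sub-Laplacian in adapted charts

In an adapted chart, $T^{1,0}$ is spanned by $W_\alpha=Z_\alpha+\phi_{\alpha\beta}\bar Z_\beta$, where $\phi$ is symmetric and $\phi(0)=0$. Integrability means
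$$
W_\alpha\phi_{\beta\gamma}=W_\beta\phi_{\alpha\gamma}. \tag{2.1}
$$
Equation (1.1) becomes $L_\phi u=u^q$, where $L_\phi$ is the conformal sub-Laplacian of $\theta_0$ for this structure.

Let $\eta^\alpha$ be the coframe dual to $W_\alpha$, and let $h=I-\phi\bar\phi$ be the Levi matrix. The structure equations determine the trace $\omega$ of the connection form by
$$
\omega(\bar W_\beta)=d\eta^\alpha(W_\alpha,\bar W_\beta),\quad \omega(T)=d\eta^\alpha(W_\alpha,T),\quad \omega+\bar\omega=d\log\det h.
$$
The curvature is $R=\operatorname{Re}h^{\alpha\bar\beta}d\omega(W_\alpha,\bar W_\beta)$. These formulas define a symmetric operator $L_\phi$ for every small symmetric $\phi$, whether or not (2.1) holds. It has the form
$$
L_\phi=-\operatorname{div}(A(\phi)\nabla\,\cdot\,)+V_\phi,
$$
where $V_\phi$ is a sum of terms $c(\phi)\nabla^2\phi$ and $c(\phi)\nabla\phi\nabla\phi$ with universal smooth coefficients. The construction commutes with similarities and unitary rotations.

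Write $L_\phi=-\Delta+L_1(\phi)+L_2(\phi)+\cdots$ for the Taylor expansion in $\phi$. To first order, $\omega(\bar Z_\beta)=-Z_\alpha\bar\phi_{\alpha\beta}$ and $R=-2\operatorname{Re}\bar Z_\alpha\bar Z_\beta\phi_{\alpha\beta}$. Hence, for compactly supported $\phi$ and $u>0$,
$$
\begin{aligned}
\langle L_1(\phi)u,u\rangle&=\operatorname{Re}\int\phi_{\alpha\beta}\Big(4\bar Z_\alpha u\,\bar Z_\beta u-\frac n{n+1}\bar Z_\alpha\bar Z_\beta(u^2)\Big)\\
&=\frac{n^2}{n+1}\operatorname{Re}\int\phi_{\alpha\beta}\,u^{q+1}\bar Z_\alpha\bar Z_\beta(u^{-2/n}).
\end{aligned} \tag{2.2}
$$

The contact vector field with real Hamiltonian $\sigma$ is $\sigma T+i(\bar Z_\alpha\sigma)Z_\alpha-i(Z_\alpha\sigma)\bar Z_\alpha$. Its flow changes the flat structure, to first order, by $\pm iZ^2\sigma$. Define
$$
\mathcal T_j=\{iZ^2\sigma:\ \sigma\text{ a real homogeneous polynomial of degree }j+2\}.
$$
Let $\mathcal I_j$ be the space of all $Z^2f$ with $f$ a complex homogeneous polynomial of degree $j+2$. Choose a real complement $\mathcal N_j$ of $\mathcal T_j$ in $\mathcal I_j$ consisting of tensors $Z^2f$ with $f$ real.

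**Lemma 2.1.**

(a) *Each $x$ near $p$ has an adapted chart in which $\phi=a_2+a_3+O(\rho^4)$ with $a_j\in\mathcal N_j$. These charts can be chosen bounded in $C^\infty$, uniformly in $x$.*

(b) *There is an adapted chart at $p$ in which either $\phi=O(\rho^{\max\{2,n\}})$, or $\phi=a+O(\rho^{m+1})$ with $2\le m<n$ and $0\ne a\in\mathcal N_m$.*

*Proof.* A Darboux chart, a left translation and a linear symplectic map give uniformly bounded adapted charts.

If $\phi=O(\rho^m)$, then (2.1) shows that each Taylor term $a_j$ with $j<2m$ satisfies $Z_\alpha(a_j)_{\beta\gamma}=Z_\beta(a_j)_{\alpha\gamma}$. Regard polynomials as polynomials in $(z,\bar z,\bar w)$, so that $Z_\alpha=\partial/\partial z_\alpha$. Two applications of the Poincaré lemma give $a_j\in\mathcal I_j$.

The time-one flow of a homogeneous Hamiltonian $\sigma$ of degree $j+2\ge3$ changes $\phi$ by $\pm iZ^2\sigma+O(\rho^{j+1})$. We can therefore remove the $\mathcal T_j$ components successively.

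Finally, $\mathcal N_1=0$. Indeed, the monomials of degree three not killed by $Z^2$ have type $zzz$ or $zz\bar z$, and $Z^2$ kills their conjugates. For a combination $f$ of them, $Z^2f=iZ^2(i\bar f-if)\in\mathcal T_1$. ∎

### 2.2. Bubbles, Fowler solutions, and the Pohozaev identity

For $0<\sigma<2n$, the convolution of $\rho^{-\sigma-2}$ with the fundamental solution is a positive function $b_\sigma$, smooth off the origin and homogeneous of degree $-\sigma$ [F, Proposition 1.13]. It satisfies
$$
-\Delta b_\sigma=\rho^{-\sigma-2}.
$$
The existence of this supersolution gives Hardy's inequality $\|v/\rho\|_{L^2}\le C\|v\|$.

The *bubbles* are the images of $U=n^n|w+i|^{-n}$ under similarities. The Cayley transform
$$
\zeta'=\frac{\sqrt2\,z}{w+i},\qquad \zeta_0=\frac{w-i}{w+i}
$$
identifies $U^{2/n}\theta_0$ with a constant multiple of the standard contact form on $\mathbb S^{2n+1}$. The measure $d\varsigma=U^{q+1}d\xi$ becomes a multiple of the round measure. Write $v=\sum v_{jk}$ for the decomposition of a function on the sphere into harmonics of bidegree $(j,k)$.

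On these harmonics the spherical operator $-\Delta_b$ has eigenvalue $\lambda_{jk}=2jk+n(j+k)$. The linearized operator $\mathcal L=-\Delta-qU^{q-1}$ therefore satisfies
$$
\langle\mathcal L(Uv),Uv\rangle=\frac2{n^2}\sum(\lambda_{jk}-n)\|v_{jk}\|_{L^2(d\varsigma)}^2. \tag{2.3}
$$
Its kernel $\mathcal K\subset E$ is the tangent space to the family of bubbles. It contains
$$
\psi_\Xi=\dot U=n\,\frac{1-|w|^2}{|w+i|^2}\,U,\qquad \psi_T=TU,
$$
which span the elements of $\mathcal K$ that are even in $z$.

Fix functions $\varpi_i\in C_c^\infty$ dual to a basis of $\mathcal K$. We choose the basis to contain $\psi_\Xi,\psi_T$, and the corresponding $\varpi_\Xi,\varpi_T$ to be even in $z$. Call $e$ *normalized* if all $\langle\varpi_i,e\rangle$ vanish. Then
$$
\|e\|\le C\|\mathcal Le\|_{E^*}\qquad\text{for normalized }e\in E. \tag{2.4}
$$
If $v_k\to U$ in $L^1_{loc}$, the implicit function theorem gives similarities tending to the identity after which $v_k-U$ is normalized. All these notions transfer to any bubble, with constants uniform on compact families of bubbles.

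Define
$$
\mathcal P(u;r)=\int\Big[\dot u\,\nabla u\cdot\nabla\chi_r-(\Xi\chi_r)\Big(\frac{|\nabla u|^2}2-\frac{u^{q+1}}{q+1}\Big)\Big].
$$
Integration by parts gives
$$
\mathcal P(u;r)-\mathcal P(u;r')=\int(-\Delta u-u^q)\,\dot u\,(\chi_r-\chi_{r'}). \tag{2.5}
$$
For a flat solution, $\mathcal P(u)$ is thus independent of $r$ and invariant under dilations. It is the usual Pohozaev invariant up to normalization. We use the following results.

**Theorem 2.2.**

(a) [CLMR, Li, LLM] *Every positive solution of $-\Delta u=u^q$ on $\mathbb H^n$ is a bubble.*

(b) [LZ, Theorem 1.3] *A positive solution on $\mathbb H^n\setminus\{0\}$ is a bubble if $\mathcal P=0$, and a Fowler solution otherwise. Two Fowler solutions with the same $\mathcal P$ differ by a dilation. Up to dilation, they consist of one homogeneous solution and a smooth family, parametrized by $\mathcal P$, for which $\rho^nF$ is periodic in $\log\rho$.*

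(c) [LZ, Theorem 1.5] *Let $F$ be a Fowler solution. Suppose that $-\Delta J=qF^{q-1}J$ on $\mathbb H^n\setminus\{0\}$ and $\rho^n|J|\le C(1+|\log\rho|)$. If $F$ is not homogeneous, then $J$ is a combination of $\dot F$ and the derivative of the family with respect to $\mathcal P$. If $F$ is homogeneous, then $J=c\rho^{-n}\varphi\cos(\nu\log\rho+\alpha)$, where $\nu>0$ and $\varphi>0$ is homogeneous of degree zero.*

### 2.3. The quadratic form

Put
$$
[\phi]=\sum_{j=0}^2(1+\rho)^j|\nabla^j\phi|,\qquad \|\phi\|_*=\big\|[\phi](1+\rho)^{-1}U\big\|_{L^2}.
$$
Then $\|\phi\|_*<\infty$ if $[\phi]\le C(1+\rho)^m$ with $m<n$. When $\sup[\phi]$ is small, the form of $L_\phi$ and Hardy's inequality give
$$
\|L_\phi+\Delta\|_{E\to E^*}\le C\sup[\phi],\qquad |(L_\phi+\Delta)U|\le C[\phi](1+\rho)^{-2}U. \tag{2.6}
$$
In particular, $\|(L_\phi+\Delta)U\|_{E^*}\le C\|\phi\|_*$. The same bounds hold with $U$ replaced on the left by an element of $\mathcal K$. They hold for Taylor remainders with the corresponding higher power of $[\phi]$.

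Since $Z^2(V^{-2/n})=0$ for every bubble $V$, formula (2.2) gives $\langle L_1(\phi)V,V\rangle=0$. Differentiating in $V$, we obtain
$$
\langle L_1(\phi)U,\psi\rangle=0\qquad(\psi\in\mathcal K). \tag{2.7}
$$
These identities extend by continuity to all $\phi$ with $\|\phi\|_*<\infty$. For such $\phi$ we can solve
$$
\mathcal Le=-L_1(\phi)U \tag{2.8}
$$
and define
$$
\mathcal Q(\phi)=\tfrac12\langle L_2(\phi)U,U\rangle+\tfrac12\langle L_1(\phi)U,e\rangle .
$$
This quadratic form is independent of the choice of $e$ and continuous for $\|\cdot\|_*$. We write $\mathcal Q(\cdot,\cdot)$ for its polarization and $\mathcal Q_V$ for the same form at a bubble $V$.

Set $\kappa_{jk}=j(j-1)(k+n)(k+n+1)$ and
$$
\mathcal G(v)=\sum_{j,k\ge2}\frac{\kappa_{jk}\kappa_{kj}}{\lambda_{jk}-n}\|v_{jk}\|^2_{L^2(d\varsigma)} .
$$

**Lemma 2.3.** *For a real polynomial $f$ of degree at most $n+1$,*
$$
\mathcal Q(Z^2f)=-c_n\,\mathcal G(U^{2/n}f),\qquad c_n>0. \tag{2.9}
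$$
*Moreover:*

(a) *$\mathcal Q_V(a)<0$ for every bubble $V$ and every $0\neq a\in\mathcal N_m$ with $m<n$.*

(b) *If $n\ge4$, then $\mathcal Q(a,\Xi a)<0$ for every $0\ne a\in\mathcal N_2\oplus\mathcal N_3$.*

*Proof.* **Step 1: the Hessian on the sphere.** Let $\mathcal Dv=Z^2(U^{-2/n}v)$. By the conformal transformation law of the connection [Le], $\mathcal Dv$ is the covariant Hessian $v_{\alpha\beta}$ of $U^{2/n}\theta_0$ in a unitary frame.

On the standard sphere, a harmonic of bidegree $(j,k)$ satisfies $v_\alpha{}^\alpha=-j(k+n)v$ and $v_0=i(j-k)v$. The commutation formula gives
$$
v_{\alpha\beta}{}^\beta=\big(-j(k+n)-(j-k)+n+1\big)v_\alpha=-(j-1)(k+n+1)v_\alpha .
$$
Hence $\mathcal D^*\mathcal D$ acts on this bidegree as a fixed positive multiple of $\kappa_{jk}$. Polarizing (2.2) gives, for real $v$,
$$
\langle L_1(\phi)U,Uv\rangle=-\frac n{n+1}\operatorname{Re}\int\phi\cdot\overline{\mathcal Dv}\,d\varsigma. \tag{2.10}
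$$

**Step 2: compactly supported $f$.** Let $f\in C_c^\infty$ be real. Pull back the flat structure and $U^{2/n}\theta_0$ by the contact flow of $f$. We obtain solutions $u^s$ for tensors $\phi^s=\pm isZ^2f+O(s^2)$, with constant energy
$$
\tfrac12\langle L_{\phi^s}u^s,u^s\rangle-\tfrac1{q+1}\int(u^s)^{q+1}.
$$
The derivative of $u^s$ at $s=0$ solves (2.8). The $O(s^2)$ part of $\phi^s$ does not contribute at second order, because $\langle L_1(\cdot)U,U\rangle=0$. The coefficient of $s^2$ in the energy is therefore $\mathcal Q(iZ^2f)$, and it vanishes.

Next, $\langle L_2(\phi)U,U\rangle$ is unchanged under $\phi\mapsto i\phi$. Indeed, under $z\mapsto e^{i\alpha}z$ the tensor $\phi$ has weight two and horizontal derivatives have weight $\pm1$. Each monomial in the integrand contains exactly two horizontal derivatives. Thus only products of $\phi$ with $\bar\phi$ can occur.

Put $v=U^{2/n}f$. By (2.10), the sources in (2.8) for $\phi=\mathcal Dv$ and $\phi=i\mathcal Dv$ have components proportional to $(\kappa_{jk}+\kappa_{kj})v_{jk}$ and $i(\kappa_{jk}-\kappa_{kj})v_{jk}$, with the same constant. By (2.3),
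$$
\mathcal Q(\mathcal Dv)-\mathcal Q(i\mathcal Dv)=-c\sum_{j+k\ge2}\frac{(\kappa_{jk}+\kappa_{kj})^2-(\kappa_{jk}-\kappa_{kj})^2}{\lambda_{jk}-n}\|v_{jk}\|^2 .
$$
This proves (2.9) for $f\in C_c^\infty$.

**Step 3: polynomials.** As $R\to\infty$, we have $Z^2(\chi_Rf)\to Z^2f$ in $\|\cdot\|_*$ and $U^{2/n}\chi_Rf\to v$ in $L^2(d\varsigma)$. Since $\mathcal G$ is a closed form, (2.9) follows.

Suppose $\mathcal G(v)=0$. Then only components with $j\le1$ or $k\le1$ occur. The real function $v'=2\operatorname{Re}(-i\sum_{j\ge2}v_{jk})$ satisfies $\mathcal Dv=i\mathcal Dv'$ in distributions. Thus $Z^2f=iZ^2\sigma$ with $\sigma\in L^2_{loc}$ real.

Convolve on the left with a real test function that reproduces polynomials of degree at most $n+1$. This commutes with $Z^2$, so we may assume that $\sigma$ is smooth. Comparing Taylor expansions shows that every homogeneous part of $Z^2f$ lies in the corresponding $\mathcal T_j$.

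A similarity changes the top-degree part of a polynomial only by a positive factor, which proves (a). For (b), the symmetry $z\mapsto-z$ gives $\mathcal Q(a_2,a_3)=0$. Hence $\mathcal Q(a,\Xi a)=2\mathcal Q(a_2)+3\mathcal Q(a_3)$. ∎

The next lemma computes the obstruction to solving the equation near a bubble.

**Lemma 2.4.** *Let $\gamma_k>0$. Suppose that $\sup[\phi_k]\to0$ and that $\phi_k/\gamma_k\to a$ in $\|\cdot\|_*$, where $a$ is a polynomial tensor of degree less than $n$. Let $v_k=U+e_k$, where $e_k\to0$ a.e. and $e_k/\gamma_k$ converges weakly in $E$ to a solution $e$ of (2.8) with $\phi=a$. Assume that $q\le2$ or $|e_k|\le CU$. Then, for $Y\in\{\Xi,T\}$,*
$$
\gamma_k^{-2}\langle L_{\phi_k}v_k-(v_k)_+^q,\psi_Y\rangle\to-2\mathcal Q(a,Ya).
$$

*Proof.* The remainder $(v_k)_+^q-U^q-qU^{q-1}e_k$ is bounded by $CU^{q-2}e_k^2$. We have $|\psi_Y|\le CU$, and $E$ embeds compactly in $L^2(U^{q-1}d\xi)$. Using $\mathcal L\psi_Y=0$, (2.6) and (2.7), we find that the limit is
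$$
\langle L_2(a)U,\psi_Y\rangle+\langle L_1(a)\psi_Y,e\rangle-\frac{q(q-1)}2\int U^{q-2}e^2\psi_Y. \tag{2.11}
$$

Let $U^s$ be the bubbles obtained from $U$ by the flow of $Y$. Let $\mathcal L^s$ be their linearized operators and put $g^s=L_1(a)U^s$. Choose solutions of $\mathcal L^se^s=-g^s$ depending continuously on $s$, with $e^0=e$. By the symmetry of $\mathcal L^s$,
$$
\langle g^s,e^s\rangle-\langle g^0,e^0\rangle=\langle g^s-g^0,e^s+e^0\rangle+\langle(\mathcal L^s-\mathcal L^0)e^s,e^0\rangle .
$$
Dividing by $s$ shows that (2.11) equals $\frac d{ds}\mathcal Q_{U^s}(a)$ at $s=0$. By covariance, this derivative is $-2\mathcal Q(a,Ya)$. ∎

## 3. The a priori upper bound

**Lemma 3.1.** *Every solution of (1.1) is bounded below by a positive constant near $p$.*

*Proof.* Use a chart with $\phi=O(\rho^2)$. On a small punctured ball $L_\phi b_1>0$, so the maximum principle holds there. Also $L_\phi(1+C|z|^2)\le0$ for large $C$, after shrinking the ball. For a fixed small $c>0$, comparison gives $u+\varepsilon b_1\ge c(1+C|z|^2)$ for every $\varepsilon>0$. Let $\varepsilon\to0$. ∎

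**Proposition 3.2.** *Under either hypothesis of Theorem 1.1, $u\le C\,d(\cdot,p)^{-n}$ near $p$.*

*Proof.* Suppose not.

**Step 1: rescaling.** The doubling lemma [PQS] gives points $x_k\to p$ such that $u(x_k)^{1/n}d(x_k,p)\to\infty$ and $u\le2^nu(x_k)$ within distance $k\,u(x_k)^{-1/n}$ of $x_k$. By Theorem 2.2(a), the rescalings of $u$ at $x_k$ converge to a bubble. We may therefore move $x_k$ to a local maximum point of $u$.

Take the charts of Lemma 2.1(a) at $x_k$. For suitable $\ell_k\to0$, the functions $v_k=\ell_k^nu\circ\delta_{\ell_k}$ converge locally smoothly to $U$. The point $p_k$ corresponding to $p$ tends to infinity. Lemma 3.1 gives $v_k\ge c\ell_k^n$ for $\rho\le c/\ell_k$.

Let $\phi_k$ be the rescaled tensor multiplied by $\chi_{\ell_k^{-2/3}}$. Then $\sup[\phi_k]\to0$. After similarities tending to the identity, we may assume that $v_k-U$ is normalized.

**Step 2: truncation.** We have $v_k>2U$ when $C\ell_k^{-1/2}\le\rho\le c/\ell_k$. Define $\tilde v_k=\min\{v_k,2U\}$ for $\rho\le\frac12\ell_k^{-2/3}$ and $\tilde v_k=2U$ elsewhere. Put
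$$
e_k=\tilde v_k-U,\qquad \mathcal C_k=\{\tilde v_k=2U\}.
$$
Then $|e_k|\le U$, and $e_k=U$ on $\mathcal C_k$. The sets $\mathcal C_k$ leave every compact set, so $e_k$ is normalized.

Kato's inequality gives
$$
L_{\phi_k}\tilde v_k-\tilde v_k^q=\mu_k+h_k,\qquad h_k=1_{\mathcal C_k}\big(2(L_{\phi_k}+\Delta)U-(2^q-2)U^q\big), \tag{3.1}
$$
where $\mu_k\ge0$ is a measure supported outside any given compact set for large $k$. A priori this holds away from $p_k$. But $\tilde v_k$ is bounded and a point has zero capacity. Caccioppoli's inequality with cutoffs at $p_k$ then shows that $\tilde v_k\in E$ and that (3.1) holds across $p_k$.

**Step 3: the limit tensor.** Put $\gamma_k=\|e_k\|+\|\phi_k\|_*$. Since $e_k=U$ for $\rho\ge C\ell_k^{-1/2}$, Hardy's inequality gives
$$
\gamma_k\ge c\,\ell_k^{n/2}. \tag{3.2}
$$
If $n\le3$, then $\|\phi_k\|_*\le C\ell_k^{\min\{2,n-1/4\}}=o(\gamma_k)$, and we set $a=0$.

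If $n\ge4$, the remainder $O(\rho^4)$ in Lemma 2.1(a) contributes $O(\ell_k^{\min\{4,n-1/4\}})$ to $\|\phi_k\|_*$. For $n\le7$ this is $o(\gamma_k)$ by (3.2).

For $n\ge8$ we use the second hypothesis. It implies that $|a_2|+|a_3|$ is bounded below in the charts at $x_k$. Otherwise a limiting chart at $p$ would have $\phi=O(\rho^4)$, and hence $S=O(\rho^2)$. Thus $\gamma_k\ge c\ell_k^3$, and the remainder is again $o(\gamma_k)$.

In all cases $\phi_k/\gamma_k\to a$ in $\|\cdot\|_*$, where $a=0$, or $n\ge4$ and $a\in\mathcal N_2\oplus\mathcal N_3$.

**Step 4: the balance of signs.** On $\mathcal C_k$ we have
$$
|h_k|\le C[\phi_k](1+\rho)^{-2}U+CU^{q-1}|e_k| .
$$
These sets escape to infinity and $\phi_k/\gamma_k$ converges in $\|\cdot\|_*$. Hardy's inequality and $|\psi_\Xi|\le C e_k$ on $\mathcal C_k$ therefore give
$$
\int|h_k|\,(|e_k|+|\psi_\Xi|)=o(\gamma_k^2). \tag{3.3}
$$
By (3.1), the weak limit $e$ of $e_k/\gamma_k$ solves (2.8) with $\phi=a$. Lemma 2.4 yields
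$$
\langle\mu_k,\psi_\Xi\rangle=-2\gamma_k^2\mathcal Q(a,\Xi a)+o(\gamma_k^2).
$$
On the support of $\mu_k$ we have $\psi_\Xi\le-\frac n2U$, so the left side is at most $-\frac n2\langle\mu_k,U\rangle$. Lemma 2.3(b) now forces
$$
a=0,\qquad \langle\mu_k,U\rangle=o(\gamma_k^2).
$$
In particular $\|\phi_k\|_*=o(\gamma_k)$. Also $e=0$, since $e$ is a normalized element of $\mathcal K$.

Finally, test (3.1) with $e_k$. Using $e_k\le U$, (2.6) and (3.3), we get
$$
\|e_k\|^2\le C\int U^{q-1}e_k^2+C\|\phi_k\|_*\|e_k\|+C\langle\mu_k,U\rangle+o(\gamma_k^2)=o(\gamma_k^2).
$$
This contradicts the definition of $\gamma_k$. ∎

## 4. Local analysis under the upper bound

In this section $n$ is arbitrary and $u\le C\rho^{-n}$. We use the chart of Lemma 2.1(b). In its first alternative, we set $m=n-\frac14$.

Put $\mathfrak m(r)=r^n\max_{\rho=r}u$. The Harnack inequality and interior estimates show that, on each fixed annulus, $u_r$ is comparable to $\mathfrak m(r)$ and its derivatives are $O(\mathfrak m(r))$. Since $\phi=O(\rho^2)$, identity (2.5) gives a constant $\mathcal P_0$ with
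$$
\mathcal P(u;r)=\mathcal P_0+O(r^2). \tag{4.1}
$$
Every limit of $u_r$ as $r\to0$ is zero or a positive solution on $\mathbb H^n\setminus\{0\}$, and has invariant $\mathcal P_0$.

**Proposition 4.1.** *If $\mathcal P_0=0$, the singularity is removable.*

*Proof.* Suppose first that $\mathfrak m(r)\to0$. Then $u^{q-1}=o(\rho^{-2})$, so $b_{1/4}$ and $b_{n+1/2}$ are supersolutions of $L_\phi-u^{q-1}$ near $0$. Comparison gives $u\le Cb_{1/4}+\varepsilon b_{n+1/2}$ for all $\varepsilon>0$. Hence $u\le C\rho^{-1/4}$, and $u^q\in L^s$ for some $s>n+1$. The equation holds across $0$. Subelliptic regularity and Lemma 3.1 give a smooth positive extension.

Now suppose that $\mathfrak m(r)\not\to0$. We derive a contradiction.

**Step 1: peaks and necks.** By Theorem 2.2(b), the nonzero limits of $u_r$ are bubbles $V$ with $\rho^nV\le C$. Modulo dilations, these form a compact family.

Hence there are $\varepsilon_0,K_0>0$ with the following property. For each such $V$, the function $r^n\max_{\rho=r}V$ exceeds $2\varepsilon_0$ somewhere, and it is below $\varepsilon_0/2$ outside an interval whose endpoints have ratio $K_0$.

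Choose $\ell_1>\ell_2>\cdots$ to be a maximal set of small radii with $\mathfrak m\ge\varepsilon_0$ whose mutual ratios are at least $2K_0$. By compactness:

- $\ell_{k+1}/\ell_k\to0$;
- $u_{\ell_k}$ approaches a compact family of bubbles;
- $\mathfrak m(r)\to0$ as $r\to0$ and the distance from $\log r$ to $\{\log\ell_k\}$ tends to infinity.

Let $r_k$ minimize $\mathfrak m$ on $[\ell_k,\ell_{k-1}]$, and put $\tau_k=\mathfrak m(r_k)$. Then $\tau_k\to0$ and $\ell_k\ll r_k\ll\ell_{k-1}$.

Every limit of $u_{r_k}/\tau_k$ is positive and harmonic on $\mathbb H^n\setminus\{0\}$. By the Bôcher and Liouville theorems it equals $A+B\rho^{-2n}$. Minimality of $r_k$ gives $A=B=\frac12$. The quadratic part of $\mathcal P$ on this function is $nAB\int\nabla\rho^{-2n}\cdot\nabla\chi_1>0$. Therefore
$$
\pi_k:=\mathcal P(u;r_k)^{1/2}\asymp\tau_k .
$$

The function $\rho^{-2n}-b_{2n-1}$ is a positive subsolution of $L_\phi$ near $0$. Comparison from the sphere $\rho=\ell_k$ gives $\tau_k\ge c(\ell_k/r_k)^n$. Lemma 3.1 gives $\tau_k\ge cr_k^n$. Thus
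$$
\tau_k\ge c\,\ell_k^{n/2}. \tag{4.2}
$$

**Step 2: the energy estimate.** Set
$$
v_k=\big((\chi_{r_k}-\chi_{r_{k+1}})u\big)_{\ell_k},\qquad \phi_k=(\chi_{2r_k}\phi)\circ\delta_{\ell_k},\qquad \gamma_k=\ell_k^m .
$$
Then
$$
\sup([\phi_k]+[\Xi\phi_k])\le Cr_k^2,\qquad \|\phi_k\|_*+\|\Xi\phi_k\|_*\le C\gamma_k .
$$
The error $h_k=L_{\phi_k}v_k-v_k^q$ is supported in the two cutoff annuli. By Hardy's inequality, $\|h_k\|_{E^*}\le C(\tau_k+\tau_{k+1})$.

Write $v_k=V_k+e_k$, where $V_k$ is a bubble in a compact family and $e_k$ is normalized relative to $V_k$. By Step 1,
$$
v_k^q-V_k^q=\big(qV_k^{q-1}+o(1)\rho^{-2}\big)e_k,
$$
with $o(1)$ uniform on $\mathbb H^n$. Estimates (2.4) and (2.6) give
$$
\|e_k\|\le C(\gamma_k+\pi_k+\pi_{k+1}). \tag{4.3}
$$

**Step 3: the Pohozaev increment.** Let $L'_\phi[\cdot]$ denote the derivative of $L_\phi$ in $\phi$. For $v\in C_c^\infty$, differentiate the identity $\langle L_\phi v_\lambda,v_\lambda\rangle=\langle L_{\phi\circ\delta_{1/\lambda}}v,v\rangle$ at $\lambda=1$. This gives
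$$
\langle(L_\phi+\Delta)v,\dot v\rangle=-\tfrac12\langle L'_\phi[\Xi\phi]v,v\rangle .
$$
Insert this in (2.5). Replacing $u$ by its cutoff changes the integrand only on the two annuli, so
$$
\pi_k^2-\pi_{k+1}^2=\tfrac12\langle L'_{\phi_k}[\Xi\phi_k]v_k,v_k\rangle+O\big(r_k^2(\pi_k^2+\pi_{k+1}^2)\big). \tag{4.4}
$$
Since $\langle L_1(\Xi\phi_k)V_k,V_k\rangle=0$, the first term on the right is
$$
O(\gamma_k^2+\gamma_k\|e_k\|+r_k^2\|e_k\|^2).
$$
Use (4.3), and divide by $\pi_k+\pi_{k+1}$ if this sum exceeds $\gamma_k$. In either case,
$$
|\pi_k-\pi_{k+1}|\le C\gamma_k+Cr_k^2(\pi_k+\pi_{k+1}).
$$
The sequences $\gamma_k$ and $r_k$ decay faster than geometrically, and $\pi_k\to0$. Summing from $k$ to infinity gives
$$
\sup_{j\ge k}\pi_j\le C\gamma_k. \tag{4.5}
$$

**Step 4: conclusion.** If $m=n-\frac14$, then (4.5) contradicts (4.2).

Otherwise $\phi_k/\gamma_k\to a$ and $\Xi\phi_k/\gamma_k\to ma$ in $\|\cdot\|_*$, where $0\ne a\in\mathcal N_m$. Let $V_k\to V$. By (4.3) and (4.5), $e_k/\gamma_k$ has a weak limit. The supports of $h_k$ escape to $0$ and to infinity, and points have zero capacity. The limit therefore solves (2.8) for the tensor $a$ at the bubble $V$. Hence (4.4) becomes
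$$
\pi_k^2-\pi_{k+1}^2=\big(2m\,\mathcal Q_V(a)+o(1)\big)\gamma_k^2 .
$$
By (4.5), $\pi_{k+1}\le C\gamma_{k+1}=o(\gamma_k)$. It follows that $\mathcal Q_V(a)\ge0$, contrary to Lemma 2.3(a). ∎

**Proposition 4.2.** *If $\mathcal P_0\ne0$, the singularity is of Fowler type.*

*Proof.* We use the Jacobi field argument of [KMPS, LZ]. By Theorem 2.2(b), all limits of $u_r$ are dilates of one Fowler solution $F$.

Fix an annulus $\mathcal A$ so wide that $\mathcal A\cap\delta_e\mathcal A$ contains a full period of $F$. If $F$ is homogeneous, any nonempty overlap will do. Put
$$
D(s)=\min_\lambda\|u_{e^{-s}}-F_\lambda\|_{L^\infty(\mathcal A)},\qquad \tilde D(s)=D(s)+e^{-s/2}.
$$
Then $\tilde D(s)\to0$. We claim that for some $N$ and all large $s$,
$$
\tilde D(s)\le\tfrac12\max_{|s'-s|\le N}\tilde D(s'). \tag{4.6}
$$

If not, there are $s_i,N_i\to\infty$ with $\tilde D(s')\le2\tilde D(s_i)$ for $|s'-s_i|\le N_i$. In particular, $e^{-s_i/2}=o(D(s_i))$. Let $F^i$ be a minimizing dilate at $s_i$, and put
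$$
J_i=(u_{e^{-s_i}}-F^i)/D(s_i).
$$
Minimizing dilates on consecutive overlapping annuli differ by $O(D(s_i))$. Thus $\rho^n|J_i|\le C(1+|\log\rho|)$ on an exhausting sequence of annuli.

The perturbation of the flat equation is $O(e^{-2s_i})=o(D(s_i)^2)$ on compact sets. Therefore $J_i$ converges smoothly to a Jacobi field $J$ as in Theorem 2.2(c), at a dilate that we again call $F$. By minimality, $J$ has distance $1$ from $\mathbb R\dot F$ in $L^\infty(\mathcal A)$. By (4.1),
$$
\mathcal P(F^i+D(s_i)J_i;1)-\mathcal P(F^i)=o(D(s_i)^2). \tag{4.7}
$$

If $F$ is not homogeneous, (4.7) gives $d\mathcal P_F(J)=0$. Theorem 2.2(c) then forces $J\in\mathbb R\dot F$, a contradiction.

Suppose that $F$ is homogeneous. For every smooth function $J'$, integration by parts gives
$$
d\mathcal P_F(J')=\int\nabla\chi_1\cdot(\dot F\nabla J'-J'\nabla\dot F)=0,
$$
since $\dot F=0$. The same computation shows that the quadratic term of $\mathcal P$ on the Jacobi field $J$ is
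$$
\tfrac12\int\nabla\chi_1\cdot(\dot J\nabla J-J\nabla\dot J).
$$
For $J=c\rho^{-n}\varphi\cos(\nu\log\rho+\alpha)$, this equals
$$
\tfrac12c^2\nu^2\int\rho^{-2n-1}\varphi^2\chi'(\rho)|\nabla\rho|^2 .
$$
By (4.7) it vanishes, so $c=0$. This is again a contradiction, and (4.6) follows.

Iterating (4.6) gives $D(s)\le Ce^{-\beta s}$ for some $\beta>0$. The minimizing dilates on consecutive annuli then converge at the same rate to a single Fowler solution. ∎

## 5. Construction of singular solutions in large dimensions

We first show that the sign in Lemma 2.3(b) is lost in degree four. Let $H=\operatorname{Re}(z_1^2\bar z_2^2)$.

**Lemma 5.1.** *For all large $n$ there is $f^*\in\operatorname{span}\{H,|z|^2H\}$ such that $a^*=Z^2f^*$ satisfies*
$$
\mathcal Q(a^*,\Xi a^*)>0,\qquad \mathcal Q(a^*,Z^2H)\ne0 .
$$

*Proof.* Let $f^\lambda=(\lambda^2-\frac12\lambda^4|z|^2)H$. Then $Z^2f^\lambda=(Z^2f^1)\circ\delta_\lambda$. On the sphere,
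$$
U^{2/n}f^\lambda=n^2H(\zeta')g_\lambda(\zeta_0),\qquad g_\lambda=\frac{\lambda^2}{|1-\zeta_0|^2}-\frac{\lambda^4(1-|\zeta_0|^2)}{|1-\zeta_0|^4}.
$$

The function $H(\zeta')$ is a harmonic of bidegree $(2,2)$. Hence $\mathcal G(H)\ge cn^3\|H\|^2$, where norms are taken in $L^2(d\varsigma)$. For $j,k\ge2$ we have $\kappa_{jk}\le\lambda_{jk}^2$ and $\lambda_{jk}-n\ge n$. Thus
$$
\mathcal G(v)\le n^{-1}\|\Delta_b^2v\|^2 .
$$

A direct computation gives $\Delta_b(Hg)=H(\mathcal A_0-n\mathcal A_1)g$, where derivatives are taken in $\zeta_0$ and
$$
\mathcal A_0=2\partial\bar\partial-2(2+\zeta_0\partial)(2+\bar\zeta_0\bar\partial),\qquad \mathcal A_1=4+\zeta_0\partial+\bar\zeta_0\bar\partial .
$$
Under the measure $H^2d\varsigma$, the variable $\zeta_0$ has density proportional to $(1-|\zeta_0|^2)^{n+3}$. This density concentrates at $0$ as $n\to\infty$.

Take $g=g_\lambda-g_\lambda(0)$. Its derivatives through order four have poles of order independent of $n$, and $\mathcal A_1^2g(0)=0$. Therefore $\|\Delta_b^2(Hg)\|=o(n^2)\|H\|$, and so $\mathcal G(Hg)=o(\mathcal G(H))$. It follows that, for fixed $\lambda$,
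$$
\mathcal G(Hg_\lambda)/\mathcal G(H)\to(\lambda^2-\lambda^4)^2 .
$$

By (2.9), $\mathcal Q(Z^2f^1)>\mathcal Q(Z^2f^{1/2})$ for large $n$. Hence $\lambda\partial_\lambda\mathcal Q(Z^2f^\lambda)=2\mathcal Q(Z^2f^\lambda,\Xi Z^2f^\lambda)$ is positive on an interval. The polynomial $\lambda\mapsto\mathcal Q(Z^2f^\lambda,Z^2H)$ is nonzero, because $\mathcal Q(Z^2H)<0$ by (2.9). Choose $\lambda$ in the interval and away from its roots. ∎

Fix such an $n>16$. For $s=(s_1,s_2)$ put
$$
f_s=s_1(f^*+s_2tH),\qquad a_s=Z^2f_s .
$$
For $b\in[\frac12U(0),2U(0)]$ define
$$
\Phi_\Xi=-2\mathcal Q(a_s,\Xi a_s)+nb\int U^q,\qquad \Phi_T=-2\mathcal Q(a_s,Ta_s). \tag{5.1}
$$
Note that $Ta_s=s_1s_2Z^2H$. Take $\delta>0$ small, then $s_->0$ small and $s_+$ large, and let $\Box=[s_-,s_+]\times[-\delta,\delta]$. By Lemma 5.1:

- $\Phi_\Xi$ has strict opposite signs on the faces $s_1=s_\pm$;
- $\Phi_T$ has strict opposite signs on the faces $s_2=\pm\delta$.

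These signs are uniform in $b$.

We also need the tensor of a graph. Let $f$ be real, compactly supported and small in $C^2$, and consider
$$
M_f=\{\operatorname{Im}w=\tfrac12|z|^2+f(z,\operatorname{Re}w)\}.
$$
Moser's proof of Gray's theorem gives an isotopy, supported in $\operatorname{supp}f$, that carries the contact structure of $M_f$ to $\ker\theta_0$. Its generator is tangent to the contact distributions. We obtain an integrable tensor $\phi[f]$ supported in $\operatorname{supp}f$.

Let $\delta z,\delta w$ be the first-order changes of the CR coordinate functions, and put $g=\delta\bar w+iz\cdot\delta\bar z$. Requiring $W_\alpha$ to annihilate the conjugate coordinates gives $\delta\bar z_\alpha=-iZ_\alpha g$ and $\delta\phi=iZ^2g$. The equation of the graph gives $\operatorname{Im}g=-f$. Tangency of the generator gives $\operatorname{Re}g=0$. Consequently, for $f$ in a fixed finite-dimensional space,
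$$
\phi[f]=Z^2f+O(|f|^2)\qquad\text{in }C^\infty. \tag{5.2}
$$
The construction preserves evenness in $z$.

**Proposition 5.2.** *There are a smooth real function $f$, vanishing to infinite order at $0$, and a solution $u$ of (1.1) on a punctured neighborhood of $0$ in $M_f$, such that $\limsup_{\xi\to0}\rho^nu=\infty$.*

*Proof.* Let $\Omega=\{\rho<r_0\}$ be so small that $\mathcal L$ is coercive on the closure of $C_c^\infty(\Omega)$ in $E$. Let $X$ be the subspace of this closure consisting of functions even in $z$.

We construct disjoint balls, centered at points $x_j\to0$ of the $t$-axis, and scales $\ell_j$. The $j$-th ball carries a perturbation depending on $s^j\in\Box$. Let $\varpi_{j,Y}$ be the translate to $x_j$ of $\ell_j^{-n-2}\varpi_Y\circ\delta_{1/\ell_j}$, and put
$$
X_k=\{e\in X:\langle\varpi_{j,Y},e\rangle=0\ \text{ for }j\le k,\ Y\in\{\Xi,T\}\}.
$$

**Step 1: the induction hypothesis.** At stage $k$ we have a continuous family $u^k_{\mathbf s}\in U+X$, indexed by $\mathbf s\in\Box^k$, solving
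$$
L_{\phi_{\mathbf s}}u-u_+^q=\sum_{j\le k}\sum_Yc_{j,Y}(\mathbf s)\,\varpi_{j,Y}. \tag{5.3}
$$
We require the following:

- the linearization is invertible from $X_k$ to $X_k^*$;
- $c_{j,\Xi}$ and $c_{j,T}$ have, on the faces of the $j$-th box, the strict signs found for (5.1);
- $|u^k_{\mathbf s}(0)-U(0)|<\frac14U(0)$.

The induction starts with $u^0=U$.

**Step 2: adding a bubble.** Choose a ball centered at a point $x=x_{k+1}$ of the $t$-axis. We take it much closer to $0$ than the earlier balls, with closure avoiding $0$, and such that $u^k_{\mathbf s}\in[\frac12U(0),2U(0)]$ on it. Translate $x$ to the origin, and fix a cutoff $\chi_r$ supported in the ball. All limits in this step are as $\ell\to0$, and all estimates are uniform in the parameters.

Put $\gamma=\ell^{n/2}$ and $\eta=\ell^{n/2-4}$. Add to the graph the function
$$
\eta\,\chi_r\,\ell^6f_s\circ\delta_{1/\ell}.
$$
Since $f_s$ has degree at most six, this function is $O(\eta)$ in a fixed finite-dimensional space. Let $\phi^\ell$ be its tensor composed with $\delta_\ell$. As $n>16$, we have $\eta^2=o(\gamma)$. Hence (5.2) gives
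$$
\sup[\phi^\ell]\to0,\qquad \phi^\ell/\gamma\to a_s\ \text{ in }\|\cdot\|_* .
$$

The implicit function theorem gives a solution $\tilde u\in u^k_{\mathbf s}+X_k$ of (5.3) for the new structure, with $\tilde u\to u^k_{\mathbf s}$ locally uniformly. We seek
$$
u^{k+1}=\tilde u+\chi_rU_{1/\ell}+e,\qquad e\in X_{k+1}.
$$
The error of the ansatz with $e=0$ has three parts:

- the structure contributes $O(\gamma)$, by (2.6);
- the cutoff contributes $O(\ell^n)$;
- the interaction is bounded by $C\min\{U_{1/\ell}^{q-1},U_{1/\ell}\}$, whose $L^{(q+1)/q}$ norm is $O(\ell^{(n+2)/2})$.

The total is $O(\gamma)$ in $X^*$.

The linearization is uniformly invertible on $X_{k+1}$. To see this, take a unit sequence whose images tend to zero. Its weak limit vanishes by the induction hypothesis. The weak limit of its rescalings is even, is normalized, and lies in $\mathcal K$, so it also vanishes. The potential term therefore tends to zero, which contradicts the unit norm.

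The contraction principle now gives $e=O(\gamma)$, continuous in the parameters, and a solution of (5.3) at stage $k+1$ with invertible linearization. The old multipliers change by $o(1)$. By local regularity, $u^{k+1}-u^k\to0$ locally uniformly away from $x$, and $\ell^nu^{k+1}(x)\to U(0)$.

**Step 3: the new multipliers.** Set $v=(u^{k+1}-\tilde u)_\ell$, extended by zero, and $B=\tilde u_\ell$. Then $\|v-U\|=O(\gamma)$. On the rescaled ball,
$$
L_{\phi^\ell}v-v_+^q=\big[(B+v)_+^q-B^q-v_+^q\big]+\sum_Yc_{k+1,Y}\varpi_Y. \tag{5.4}
$$
The bracket is bounded by $C\ell^n|v|^{q-1}$. After division by $\ell^n$, it converges a.e. to $qbU^{q-1}$, where $b=u^k_{\mathbf s}(x)$. On the rescaled ball, Hölder's inequality gives
$$
\int|v-U|^{q-1}U\le C\gamma^{q-1}|\log\ell|\to0 .
$$
Thus the pairing of the bracket with $\chi_{r/\ell}\psi_Y$ is
$$
qb\,\ell^n\int U^{q-1}\psi_Y+o(\ell^n).
$$
Here $q\int U^{q-1}\psi_\Xi=-n\int U^q$ and $\int U^{q-1}\psi_T=0$.

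By (2.7) and (5.4), $c_{k+1,Y}=o(\gamma)$. Hence weak limits of $(v-U)/\gamma$ solve (2.8) with $\phi=a_s$.

Now test (5.4) with $\chi_{r/\ell}\psi_Y$. Removing the cutoff on the left costs $O(\gamma\ell^n)$. Since $\gamma^2=\ell^n$, Lemma 2.4 yields
$$
\ell^{-n}c_{k+1,Y}\to\Phi_Y .
$$
The induction hypothesis therefore holds at stage $k+1$ when $\ell=\ell_{k+1}$ is small enough.

**Step 4: passage to the limit.** We decrease $\ell_{k+1}$ further so that:

- $\ell_{k+1}\le\rho(x_{k+1})/(k+1)$;
- the new graph function, tensor and isotopy are at most $2^{-k}\varepsilon$ in $C^{k+2}$, for a fixed small $\varepsilon>0$;
- $|u^{k+1}-u^k|\le2^{-k}\varepsilon$ on the $k$-th member of an exhaustion of $\{0<\rho\le r_0/2\}$ by compact sets, chosen to contain the earlier balls and avoid the new one.

For each $k$, the Poincaré–Miranda theorem gives $\mathbf s^{(k)}\in\Box^k$ at which all multipliers vanish. The corresponding function solves $L_\phi u=u_+^q$. It is positive, because its boundary values are positive and $L_\phi$ is coercive.

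Take a diagonal subsequence along which each coordinate of $\mathbf s^{(k)}$ converges. The graph functions converge smoothly to a function $f$ that vanishes to infinite order at $0$. The solutions converge locally uniformly on $\{0<\rho<r_0/2\}$ to a solution $u$ for $M_f$. It satisfies $u(x_j)\ge c\ell_j^{-n}$ for large $j$, and so it is positive and smooth. Finally, $\rho(x_j)^nu(x_j)\ge cj^n\to\infty$. ∎

## 6. Proofs of the main theorems

*Proof of Theorem 1.2.* In an adapted chart, $\rho$ is comparable to $d(\cdot,p)$, so Section 4 applies. If $\mathcal P_0=0$, Proposition 4.1 gives a smooth positive extension. If $\mathcal P_0\ne0$, Proposition 4.2 shows that the singularity is of Fowler type. ∎

*Proof of Theorem 1.1.* Proposition 3.2 provides the growth bound required in Theorem 1.2. ∎

*Proof of Theorem 1.3.* Take the hypersurface $M_f$ and the solution given by Proposition 5.2. Since Fowler solutions are $O(\rho^{-n})$, this singularity is neither removable nor of Fowler type. ∎
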